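# The Dehn functions of mapping tori of endomorphisms of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mapping torus of an injective endomorphism of a hyperbolic group $H$ satisfies a quadratic isoperimetric inequality unless it contains $BS(1,m)$ with $m\ge2$, in which case its Dehn function is exponential. In the first case it is virtually bicombable. If in addition $H$ is free, it is bicombable and its conjugator length is at most linear.

## Introduction

The *mapping torus* of an injective endomorphism $\phi$ of a group $H$ is the ascending HNN extension
$$G=\langle H,t\mid t^{-1}ht=\phi(h),\ h\in H\rangle,$$
which is $H\rtimes_\phi\mathbb Z$ when $\phi$ is onto. Our purpose is to determine the Dehn function of $G$ whenever $H$ is hyperbolic.

For automorphisms of finitely generated free groups the answer is known. Such a mapping torus is hyperbolic if it contains no $\mathbb Z^2$ [BF2, Br]. It always satisfies a quadratic isoperimetric inequality: Macura [Ma] proved this for polynomially growing automorphisms, and Bridson and Groves [BG] proved it in general. Their theorem was later recovered from relative hyperbolicity [GaL, Gh, DL]. Using work of Dahmani and Krishna [DK], Sun [Su] obtained the quadratic bound for automorphisms of one-ended torsion-free hyperbolic groups, and asked whether it holds for all hyperbolic groups.

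When $\phi$ is not onto, $G$ may contain $BS(1,m)=\langle a,\tau\mid \tau^{-1}a\tau=a^m\rangle$ with $m\geq2$. For free $H$, Mutanguha [Mu] proved that $G$ is hyperbolic if it contains no $BS(1,m)$ with $m\ge1$. For work on relative hyperbolicity in this setting, see [Kr] and the references there.

**Main Theorem.** *Let $G$ be the mapping torus of an injective endomorphism of a hyperbolic group. The Dehn function of $G$ is*

1. *exponential, if $G$ contains $BS(1,m)$ for some $m\ge2$;*
2. *quadratic, if $G$ contains $\mathbb Z^2$ but no such subgroup;*
3. *linear, otherwise.*

There is no restriction on torsion or on the number of ends. In particular we answer Sun's question.

**Corollary A.** *If $H$ is hyperbolic and $\phi\in\mathrm{Aut}(H)$, then $H\rtimes_\phi\mathbb Z$ satisfies a quadratic isoperimetric inequality.*

The quadratic bound comes from a stronger property. By a *bicombing* of a group $G$ with word metric $d$ we mean a $G$-equivariant map $\sigma:G\times G\times[0,1]\to G$, with $\sigma(x,y,0)=x$ and $\sigma(x,y,1)=y$, such that for some $K$
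$$d\big(\sigma(x,y,s),\sigma(x',y',s')\big)\le K\big(d(x,x')+d(y,y')+|s-s'|\,d(x,y)+1\big).$$
Thus the combing lines have linear length and fellow-travel synchronously.

**Theorem B.** *In cases (2) and (3) of the Main Theorem, a subgroup of finite index in $G$ has a bicombing.*

For the groups considered by Bridson and Groves we can say more.

**Theorem C.** *Let $G$ be the mapping torus of an injective endomorphism of a finitely generated free group, and suppose that $G$ contains no $BS(1,m)$ with $m\ge 2$. (This holds for every automorphism.) Then $G$ has a bicombing. Moreover there is a constant $K$ such that any two conjugate elements $u,u'$ are conjugate by an element of length at most $K(|u|+|u'|)$, and bound an annular diagram of area at most $K(|u|+|u'|)^2$.*

Free-by-cyclic groups need not be automatic or CAT(0); see the introduction to [BG]. The linear bound on their conjugator length was conjectured by Bridson, Riley and Sale; see [BRS, Gi]. We do not prove that our combing lines are quasigeodesics, nor that Theorem C holds for all hyperbolic $H$.

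In Part 1 we show that in cases (2) and (3), $G$ is virtually hyperbolic relative to groups assembled from simple pieces. In Part 2 we construct bicombings for such groups. In Part 3 we deduce the theorems. The isoperimetric inequalities of [BG], [Ma] and [Su] are not used.

# Part 1. The Structure of Mapping Tori

The goal of this part is the Structure Theorem of Section 1.6. Sections 1.2 and 1.3 extend to hyperbolic groups two ideas developed for free groups in [Mu]: expanding immersions and the stabilisation of pullbacks. Section 1.4 borrows the colours of [BG]. The use of the JSJ splitting in Section 1.5 follows [DK] and [Su].

## 1.1. Height and Decompositions

Our groups come with a non-zero homomorphism $\chi:G\to\mathbb Z$, the *height*. For a mapping torus, $\chi(t)=1$ and $\chi(H)=0$. An element or subgroup is *vertical* if $\chi$ does not vanish on it. We write $G_k=\chi^{-1}(k\mathbb Z)$ for $k\geq1$.

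**Definition 1.1.1.** A *cyclic decomposition* of $G$ is a cocompact action on a tree whose edge stabilisers are two-ended and vertical.

A *Seifert decomposition* is a cocompact action on a bipartite tree, with vertices called *pieces* and *walls* and with at least one piece, such that:

* each wall stabiliser is virtually $\mathbb Z^2$ and contains the incident edge stabilisers with finite index;
* each piece stabiliser $G_v$ has a vertical central element $z_v$ fixing the incident edges, $G_v/\langle z_v\rangle$ is hyperbolic, and $\langle z_v\rangle$ has finite index in the common stabiliser of any two of these edges.

The *layered* groups form the smallest class that contains the groups with a Seifert decomposition, and contains every group having a cyclic decomposition with layered vertex groups. We call $G$ *good* if it is hyperbolic relative to a finite family of layered subgroups, and *virtually good* if some $G_k$ is good.

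**Example 1.1.2.** If $A$ is hyperbolic and $\psi$ has finite order $k$ in $\mathrm{Out}(A)$, then $A\rtimes_\psi\langle t\rangle$ has a Seifert decomposition with a single piece. Indeed some $z\in t^kA$ centralises $A$, and hence commutes with $t^k$. The centraliser of $A$ is abelian, so $\prod_{0\le i<k}t^{-i}zt^i$ is central and vertical. This applies whenever $A$ is finite or two-ended.

We use Bowditch's definition [Bo2]: if $G$ acts cocompactly with finite edge stabilisers on a connected, fine, hyperbolic graph, then $G$ is hyperbolic relative to the infinite vertex stabilisers. *Fine* means that each edge lies in finitely many circuits of each length. We need the following facts.

**(R1)** Relative hyperbolicity passes to subgroups of finite index. If the peripheral subgroups are themselves relatively hyperbolic, they may be replaced by their own peripheral subgroups [DS].

**(R2)** A two-ended subgroup that is not parabolic lies in a maximal two-ended subgroup, which may be added to the peripheral family [O2].

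**(R3)** Suppose that $G$ acts cocompactly on a tree with relatively hyperbolic vertex groups and infinite edge groups that are parabolic at both ends. Replace each vertex $v$ by one vertex for each maximal parabolic subgroup of $G_v$, and attach each edge to the subgroup containing its stabiliser. Then $G$ is hyperbolic relative to the stabilisers of the components of this forest [BW, Theorem A].

In (R3), a vertex group may be regarded as hyperbolic relative to itself.

**Lemma 1.1.3.** *If $G$ is hyperbolic relative to good subgroups, or has a cyclic decomposition with good vertex groups, then $G$ is good. The same holds with "virtually good" throughout.*

*Proof.* The first case is (R1). In the second, use (R2) to make the edge groups parabolic; the added subgroups are layered. The peripheral subgroups supplied by (R3) then have cyclic decompositions with layered vertex groups. For the last sentence, note that being layered or good passes from $G$ to $G_k$, and take a common multiple of the finitely many integers involved. ∎

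We call $\phi$ *balanced* if its mapping torus contains no $BS(1,m)$ with $m\ge2$.

**Lemma 1.1.4.** *An injective endomorphism $\phi$ of a hyperbolic group $H$ is unbalanced if and only if $\phi^k(a)$ is conjugate in $H$ to $a^m$ for some $a$ of infinite order, $k\ge1$ and $|m|\ge2$. Automorphisms are balanced.*

*Proof.* Such a relation gives $\tau^{-1}a\tau=a^m$ for some $\tau\in t^kH$. Since $a$ has finite order in every proper quotient of $BS(1,m^2)$, we get $\langle a,\tau^2\rangle\cong BS(1,m^2)$.

Conversely, suppose $\tau^{-1}a\tau=a^m$ with $a$ of infinite order and $m\ge2$. Then $\chi(a)=0$, so after conjugating we have $a\in H$. Writing $\tau=t^iht^{-j}$ with $i,j\geq0$, we see that $\phi^i(a)$ is conjugate in $H$ to $\phi^j(a)^m$. If $i\le j$, then $\phi^i(a)$ is an $m^n$-th power for every $n$, which is impossible in a hyperbolic group. So $i>j$, as required. If $\phi$ were onto, the roots $\tau^na\tau^{-n}$ of $a$ would all lie in $H$, which is again impossible. ∎

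## 1.2. Splittings and Invariant Embeddings

Let $H$ be hyperbolic with infinitely many ends, and let $M$ bound the orders of its finite subgroups. A *splitting* is a minimal action on a simplicial tree with finite edge stabilisers and no global fixed point. Its vertex groups are *factors*; they are quasiconvex, hence hyperbolic. A *natural edge* is an arc joining consecutive branch points. We write $\mathrm{Ell}(S)$ for the family of subgroups that fix a point of $S$.

**Lemma 1.2.1.** *The number of orbits of natural edges in a splitting of $H$ is bounded. So is the length of a strictly monotone chain of families $\mathrm{Ell}(S)$. There is no infinite sequence $H,A_1,A_2,\dots$ in which each term is a factor of the preceding one.*

*Proof.* Consider $\sum_e1/|H_e|-\sum_v1/|H_v|$, summed over the quotient graph. This number is unchanged when we collapse a non-loop edge whose group equals an adjacent vertex group. It is therefore bounded, by accessibility for reduced splittings [BF1]. Share each edge term equally between its two ends. A vertex of valence $q\leq\infty$ in the tree then contributes $(\frac12-\frac1q)\sum1/|H_e|$, summed over the orbits of half-edges at it. So the contribution is zero if $q=2$, and is at least $1/(6M)$ per orbit of half-edges otherwise. This proves the first claim.

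If $\mathrm{Ell}(S)\subsetneq\mathrm{Ell}(S')$, we can refine $S'$ using the actions of its vertex groups on $S$. The result has elliptic family $\mathrm{Ell}(S)$ and more orbits of natural edges than $S'$. This proves the second claim. A sequence of factors likewise gives a sequence of proper refinements. ∎

Refinement also shows that an infinite factor of a factor is a factor.

A map $f:T\to T$ is *$\phi$-equivariant* if $f(hx)=\phi(h)f(x)$. An injective map that sends vertices to vertices is *expanding* if the length $|f^n(e)|$ tends to infinity for each edge $e$.

**Proposition 1.2.2 (Invariant Embeddings).** *If $\phi:H\to H$ is injective but not onto, then one of the following holds.*

1. *Some factor $A$ satisfies $\phi(A)\le A$ and $\phi^n(H)\le A$ for some $n$.*
2. *Some splitting $T$ admits an injective $\phi$-equivariant map $f:T\to T$ that is either simplicial or expanding.*

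*Proof.* Write $H_n=\phi^n(H)$. Suppose first that some factor contains some $H_n$. Let $A$ be a minimal such factor, say the stabiliser of $v$ in a splitting $S$. Let $A$ act on $S$ through $\phi$. The stabiliser of $v$ is $A\cap\phi^{-1}(A)$, which contains $H_n$. By the minimality of $A$, this action has a global fixed point. That point is $v$, since an infinite subgroup fixes at most one point. So (1) holds. From now on we assume:

$(*)$ *No $H_n$ fixes a point in a splitting of $H$.*

By collapsing edges, it follows that an $H_n$-invariant subtree of a splitting meets every $H$-orbit of edges.

Take a splitting $S_0$ with finite or one-ended vertex groups [Du]. Let $S_n\subset S_0$ be the minimal subtree of $H_n$, regarded as a splitting of $H$ through $\phi^n$. The inclusion $S_{n+1}\subset S_n$ is $\phi$-equivariant. The image under $\phi$ of a finite or one-ended group is elliptic, so the families $\mathrm{Ell}(S_n)$ increase. They are therefore constant for $n\ge N$, say.

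*Step 1: the natural edges of the $S_n$ have unbounded length.* Suppose not. The graphs $S_n/H$ then have bounded size, and the maps $S_{n+1}/H\to S_n/H$ are onto by $(*)$. For large $n$ they are isomorphisms of graphs. They then match up the infinite vertex groups, which are the same subgroups of $H$ for all $n\geq N$. Increasing $n$, we may assume that they are also bijective on all finite edge and vertex groups.

Thus $\phi$ permutes the conjugacy classes of infinite vertex groups of $S_n$, mapping each group into the next. If $A$ is one of them, then $\psi(A)\le A$ for some $\psi$ that is $\phi^k$ followed by a conjugation, with $k\ge N$. Now $\psi(A)$ lies in a one-ended vertex group $B$ of $S_0$. Since $B$ is elliptic in $S_n$ and $A\cap B$ is infinite, $B\le A$. One-ended hyperbolic groups are co-Hopfian [Se, Mo], so $\psi(B)=B$. Hence $A=B=\psi(A)$.

The inclusion $S_{n+1}\subset S_n$ therefore induces an isomorphism of quotient graphs of groups. This gives $H_{n+1}=H_n$, a contradiction.

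*Step 2: collapsing short edges.* Since $S_N$ and $S_{N+1}$ have the same elliptic subgroups, there is an $H$-equivariant quasi-isometry between them. It carries the axis of $\phi^n(h)$ uniformly close to that of $\phi^{n+1}(h)$. As $S_n$ is the union of these axes, we obtain $H$-equivariant quasi-isometries $S_n\to S_{n+1}$ with constants independent of $n\ge N$. Use them to identify the ends of these trees. There is a constant $K\geq1$ such that if two sets of ends have convex hulls at distance $r$ in one tree, their hulls are at distance at least $r/K-K$ in the other.

The natural edges of $S_n$ and $S_{n+1}$ have boundedly many different lengths. By Step 1 we can choose $n\ge N$ and $R$ so that each of them is either *short*, of length at most $R$, or *long*, of length greater than $K(R+K)$, and so that long edges exist. In either tree, the long edges correspond exactly to the partitions of the ends into two sets whose hulls are more than $R$ apart. By the choice of $R$, these partitions are the same for both trees. Hence collapsing the short edges of $S_n$ and of $S_{n+1}$ gives the same $H$-tree $T$. Its edges are the long natural edges; we allow inversions for the moment.

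Each branch point of $S_{n+1}$ is a branch point of $S_n$, and each short edge of $S_{n+1}$ is a union of short edges of $S_n$. So inclusion induces a $\phi$-equivariant map $f$ on the vertices of $T$ that preserves betweenness: $y\in[x,z]$ implies $f(y)\in[f(x),f(z)]$. Extend $f$ linearly over edges.

*Step 3: minimising.* Among all pairs $(T,f)$ with these last two properties, choose one with fewest orbits of edges. If an $H$-invariant set of edges contains all the edges in its $f$-image, it is empty or everything, since otherwise we could collapse it.

The set of edges collapsed by some power of $f$ is not everything, by $(*)$. So it is empty, and $f$ is injective. Now consider the edges with $|f^n(e)|$ bounded. If there are none, $f$ is expanding. Otherwise all edges are of this kind, and for large $n$ every edge of $f^n(T)$ is mapped to a single edge. Since $f^n(T)$ meets every orbit of edges, $f$ is simplicial. Finally, barycentric subdivision removes inversions. ∎

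## 1.3. Bounded Overlaps

**Lemma 1.3.1 (Bounded Overlap Lemma).** *Suppose that $\phi$ is balanced and that the map $f$ of Proposition 1.2.2 is expanding. There is a constant $C$ such that $f^i(e)\cap hf^j(e')$ contains at most $C$ edges, for all edges $e,e'$, all $i,j\ge1$ and all $h\in H\smallsetminus\phi(H)$.*

*Proof.* Put $T_n=f^n(T)$. It suffices to find one $n$ for which the trees $T_n\cap hT_n$ with $h\notin\phi(H)$ have uniformly bounded diameter, because the paths $f^i(e)$ with $i<n$ have bounded length.

For oriented edges $e,e'$, let $Z_n(e,e')$ be the set of $h\in H$ that carry the first edge of $f^n(e')$ to the first edge of $f^n(e)$. This set has at most $M$ elements, and $\phi$ injects it into $Z_{n+1}(e,e')$. Hence $Z_n(e,e')\subset\phi(H)$ for all $n\ge n_1$. One $n_1$ serves for all pairs, since $Z_n(ae,be')=\phi^n(a)Z_n(e,e')\phi^n(b)^{-1}$. Every branch point of $T_n$ is the $f^n$-image of a vertex. Therefore *$T_n\cap hT_n$ has no branch point if $n\ge n_1$ and $h\notin\phi(H)$.*

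Fix $n$, and consider the pairs $(h,\varepsilon)$ with $\varepsilon$ an oriented edge of $T_n\cap hT_n$. Such a pair is determined, up to $M$ choices, by the edges $\varepsilon$ and $h^{-1}\varepsilon$ of $T_n$. So these pairs form finitely many orbits under $H_n\times H_n$. Consequently the intersections that contain an edge form finitely many orbits, and each is cocompact under its stabiliser. Those without branch points are thus segments of bounded length or axes of elements of $H$.

We are done unless, for every $n\ge n_1$, some $T_n\cap hT_n$ with $h\notin\phi(H)$ is a line $\ell$. Assume this. Then $\ell=T_{n_1}\cap hT_{n_1}$, so $\ell$ is the axis of an element $c$ whose translation length is at most a constant $p$ independent of $n$. For $0\le j\le n$, let $\ell_j$ be the line $f^{-j}(\ell)$.

Let $E$ be the number of orbits of oriented edges, and put $p'=EpM$. Among any $p'+1$ consecutive edges of $\ell_j$ there are $M+1$ edges $a_0e,\dots,a_Me$, with $a_i\in H$, whose $f^j$-images begin with edges $c^{k_0}\varepsilon,\dots,c^{k_M}\varepsilon$. Here $\varepsilon$ is the first edge of $f^j(e)$. The elements $c^{-k_i}\phi^j(a_i)$ fix $\varepsilon$, so two of them coincide. Thus $\phi^j(a_ia_{i'}^{-1})\in\langle c\rangle$ for some $i\ne i'$. It follows that $\ell_j$ is the axis of an element of translation length at most $p'$.

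Choose $r$ with $|f^r(e)|>p'$ for all $e$. If $j\le n-r$, then some translate of $\ell_j$ contains one of finitely many paths $f^r(e)$. It is the axis of an element that carries the first edge of this path to another of its edges, and there are only finitely many such elements. Hence $\ell_0,\dots,\ell_{n-r}$ lie in a finite set of $H$-orbits that does not depend on $n$.

Taking $n$ large, we find an axis $\ell'$ with $f^k(\ell')=g\ell'$ for some $k\ge1$ and $g\in H$. The endomorphism $\psi(x)=g^{-1}\phi^k(x)g$ maps the two-ended stabiliser of $\ell'$ into itself. This stabiliser has a fully invariant infinite cyclic subgroup $\langle a\rangle$, generated by all $q$-th powers for a suitable $q$. So $\psi(a)=a^m$, and $|m|\ge2$ because $f$ is expanding. This contradicts Lemma 1.1.4. ∎

## 1.4. Colours and Singular Edges

Let $f$ be as in Proposition 1.2.2(2). Let $T_\infty$ be the quotient of $G\times T$ by $(gh,x)\sim(g,hx)$ and $(g,x)\sim(gt,f(x))$. It contains a copy $T_p$ of $T$ for each coset $p=gH$, and $T_p\subset T_{p^+}$, where $p^+=gtH$. The edges $[p,p^+]$ form the Bass–Serre tree of $G$, in which any two cosets have a first common successor.

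Each vertex of each $T_p$ is $G$-equivalent to a vertex $v\in T$ with $f^k(v)=hv$ for some $h\in H$ and some least $k\ge1$. Then $\tau=t^kh$ fixes $v$. If $t^ih't^{-j}$ fixes $v$, then $f^i(v)=h'f^j(v)$, so $k$ divides $i-j$. Since $\ker\chi=\bigcup\tau^nH\tau^{-n}$, we conclude that *$G_v=\langle H_v,\tau\rangle$ is the mapping torus of an injective endomorphism of the factor $H_v$.*

**Proposition 1.4.1.** *If $f$ is simplicial, $G$ has a cyclic decomposition with vertex groups $G_v$. If $f$ is expanding and $\phi$ is balanced, $G$ is hyperbolic relative to the groups $G_v$.*

*Proof.* In the simplicial case $T_\infty$ is a simplicial tree. The argument just given shows that its edge stabilisers are mapping tori of finite groups.

In the expanding case we build a 2-complex $Y$. Its vertices are the points of $T_\infty$ that are vertices of some $T_p$. It has an edge for each pair $(p,e)$ with $e$ an edge of $T_p$. This edge is the *bottom* of a 2-cell, whose *top* is the edge-path in $T_{p^+}$ with the same endpoints. Every loop can be pushed across 2-cells into a single $T_p$, so $Y$ is simply connected. The action of $G$ is cocompact with finite edge stabilisers, so each edge lies in finitely many 2-cells.

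Let $\Delta$ be a least-area diagram over $Y$ with boundary length $n$. Two cells that share an edge cannot map to the same cell of $Y$, for they would cancel. So no edge is the bottom of two cells. Call an edge *singular* if it lies in the tops of two cells. Since $f$ is injective, the bottoms of these cells belong to different trees $T_p,T_{p'}$ with $p^+=p'^+$.

The bottom of a cell lies on $\partial\Delta$ or in the top of a unique other cell. Descending in this way, we reach a boundary edge, the *colour* of the cell. The cells of one colour are connected in the dual graph of $\Delta$. This graph is planar, so at most $3n$ pairs of colours are adjacent.

Consider a colour that maps to $(p,e)$. By induction on height, the edges in the tops of its cells map to distinct edges of $Y$, all lying in the arc $e\subset T_\infty$. If a singular edge separates colours that map to $(p,e)$ and $(p',e')$, then neither of $p,p'$ equals or succeeds the other, and the edge belongs to $T_q$, where $q$ is their first common successor. Up to translation, $e$ and $e'$ appear in $T_q$ as two paths of the kind in Lemma 1.3.1. So at most $C$ singular edges separate these colours, and there are at most $3Cn$ in all.

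Choose $r$ with $|f^r(e)|\ge2$ for all $e$, and give $e$ the weight $\sum_{0\le j<r}|f^j(e)|$. Let $L$ be the largest weight. The top of each cell outweighs its bottom by at least 1. When we sum these differences over $\Delta$, only boundary edges and singular edges contribute. Hence
$$\mathrm{Area}(\Delta)\le L(1+6C)n.$$
So $Y^{(1)}$ is hyperbolic. It is also fine: a circuit of length $n$ bounds a topological disc with boundedly many cells, and only finitely many of these contain a given edge. ∎

## 1.5. Automorphisms

In this section $G=H\rtimes_\phi\mathbb Z$ with $H$ hyperbolic.

**Proposition 1.5.1.** *If $H$ is one-ended, $G$ is good.*

*Proof.* Bowditch's splitting of $H$ over two-ended subgroups [Bo1] is invariant under automorphisms, and these induce finite groups of outer automorphisms on the rigid vertex groups [Le]. Refine the Fuchsian vertices along the canonical Nielsen–Thurston reduction systems, treating $H$ as a single such vertex if it is virtually a closed surface group. Then pass to the tree of cylinders for commensurability [GuL].

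We obtain a bipartite $G$-tree, cocompact under $H$, in which the groups $H_e$ are two-ended. At vertices of the first kind $H_v$ is two-ended. At a vertex of the second kind $H_v$ is hyperbolic, distinct incident edges have finite common stabiliser in $H$, and the monodromy is either pseudo-Anosov or of finite order in $\mathrm{Out}(H_v)$.

In the pseudo-Anosov case, Thurston's hyperbolisation theorem shows that $G_v$ is, modulo a finite normal subgroup, a lattice in $\mathrm{Isom}(\mathbb H^3)$, with the incident edge groups parabolic. In the finite-order case, the central element $z_v$ of Example 1.1.2 normalises each incident $H_e$, and so fixes each incident edge.

Apply (R3), using the cusp groups at pseudo-Anosov vertices and the whole group at all others. Each resulting peripheral subgroup either is (two-ended)-by-$\mathbb Z$ or acts on a component of the complement of the pseudo-Anosov vertices, giving a Seifert decomposition. ∎

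If $N=A_1*\dots*A_p*F_r$ with the $A_i$ non-trivial, the set $\mathcal A$ of conjugates of the $A_i$ is a *free factor system*, and $\mathrm{rk}_{\mathcal A}N=p+r$ is the *Kurosh rank*. We use the following result from the first part of [DK], which extends [DL].

**Theorem 1.5.2 (Dahmani–Krishna).** *Let $N$ be finitely generated, with a free factor system $\mathcal B$ such that $p+r\geq2$ and $(p,r)\ne(2,0),(1,1)$. Let $\alpha\in\mathrm{Aut}(N)$ preserve $\mathcal B$, and suppose that no power of $\alpha$ preserves a larger proper free factor system. Then the maximal subgroups that grow polynomially relative to $\mathcal B$ form a malnormal family with finitely many conjugacy classes. Each member of $\mathcal B$ lies in one of them, each of them has smaller Kurosh rank than $N$, and $N\rtimes_\alpha\mathbb Z$ is hyperbolic relative to their normalisers.*

To handle torsion we need a relative form of this theorem. Call a cocompact bipartite $G$-tree, with black and white vertices, *admissible* if:

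* the black stabilisers are virtually good;
* each white stabiliser is, modulo a finite normal subgroup, a group $N\rtimes\mathbb Z$, where $N$ is finitely generated, has height zero, and has an invariant free factor system $\mathcal A$;
* the edges at that white vertex correspond equivariantly and bijectively to the members of $\mathcal A$.

**Lemma 1.5.3.** *A group with an admissible tree is virtually good.*

*Proof.* We induct on the largest Kurosh rank at a white vertex. If it is at most 1, each white vertex is either a leaf or is isolated with $N$ cyclic. Then the group is a black stabiliser or is covered by Example 1.1.2.

At each white vertex of rank at least 2, choose a maximal proper free factor system $\mathcal B$ that is preserved by a power of the monodromy and whose members contain those of $\mathcal A$. Pass to a subgroup $G_k$ so that these systems are preserved.

If $\mathcal B$ has type $(2,0)$ or $(1,1)$, its one-edge free splitting is invariant and gives a cyclic decomposition of the white stabiliser. Otherwise Theorem 1.5.2 applies. In both cases the new vertex groups, or peripheral subgroups, are the normalisers of the members $P$ of a malnormal family in $N$. Each $A\in\mathcal A$ lies in a unique $P$, and its normaliser normalises $P$. Moreover
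$$\mathrm{rk}_{\mathcal A}P=\mathrm{rk}_{\mathcal B}P+\sum(\mathrm{rk}_{\mathcal A}B-1)<\mathrm{rk}_{\mathcal A}N.$$
Here the sum is over the $P$-conjugacy classes of members of $\mathcal B$ in $P$, which are non-conjugate in $N$ by malnormality.

Refine the tree at the white vertices of the first sort, and collapse the old edges to get a cyclic decomposition. To each of its vertex groups apply (R3), using the peripheral structures at white vertices of the second sort. The resulting peripheral subgroups have admissible trees of smaller rank. Lemma 1.1.3 completes the induction. ∎

**Proposition 1.5.4.** *Suppose that $H$ has infinitely many ends and that the mapping tori of automorphisms of its factors are virtually good. Then $G$ is virtually good.*

*Proof.* Let $k$ be the least order of an edge group in a splitting of $H$. Among the splittings whose edge groups all have order $k$, choose $T$ with $\mathrm{Ell}(T)$ minimal. Its vertex groups are elliptic in every other such splitting, since otherwise we could refine $T$. So $\mathrm{Ell}(T)$ is $\phi$-invariant, and there is a $\phi$-equivariant map $T\to T$. This map is onto by minimality, so $\phi$ also preserves the set of edge stabilisers.

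We form a version of the tree of cylinders [GuL]. Its white vertices are the edge stabilisers $C$ of $T$, its black vertices are the vertex stabilisers of order greater than $k$, and its edges record inclusion. It is a tree because the subtrees $\mathrm{Fix}(C)$ partition the edges of $T$ and can meet only at black vertices. The group $G$ acts on it by conjugation, and the black stabilisers are mapping tori of automorphisms of factors.

The normaliser $N_H(C)$ is finitely generated, being quasiconvex. The group $N=N_H(C)/C$ acts cocompactly on $\mathrm{Fix}(C)$ with trivial edge groups, and its non-trivial vertex groups form an invariant free factor system. Each member of this system corresponds to an edge at the white vertex $C$. Any other edge at $C$ has stabiliser $C$ in $H$, so its stabiliser in $G$ is two-ended and vertical. These other edges define a cyclic decomposition of $G$ whose vertex groups have admissible trees. Now apply Lemmas 1.5.3 and 1.1.3. ∎

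## 1.6. The Structure Theorem

Call a group *cyclically layered* if it is built from vertical copies of $\mathbb Z$ by iterated cyclic decompositions.

**Structure Theorem.** *The mapping torus $G$ of a balanced injective endomorphism of a hyperbolic group $H$ is virtually good. If $H$ is free, $G$ is hyperbolic relative to cyclically layered subgroups.*

*Proof.* If $H$ is finite or one-ended, $\phi$ is onto. If $H$ is two-ended, with a fully invariant infinite cyclic subgroup $\langle a\rangle$, then $\phi(a)=a^{\pm1}$, and comparing indices shows that $\phi$ is onto. These cases are covered by Example 1.1.2 and Proposition 1.5.1.

Otherwise, by Lemma 1.2.1, we may assume the result for all factors of $H$. If $\phi$ is onto, use Proposition 1.5.4. If not, use Proposition 1.2.2. In case (1), $G=\langle A,t\rangle$ is the mapping torus of $\phi|_A$. In case (2), apply Proposition 1.4.1 and Lemma 1.1.3. The endomorphisms that arise are balanced because their mapping tori lie in $G$.

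Now let $H$ be free. If $\phi$ is onto, $G$ is hyperbolic relative to mapping tori of polynomially growing automorphisms of finitely generated free groups [GaL, Gh, DL]. As is well known, these are cyclically layered. Indeed, the top stratum of a relative train track representative [BH] is permuted, and collapsing the lifts of the lower strata gives a cyclic decomposition whose vertex groups are of the same kind, with smaller rank. If $\phi$ is not onto, the induction above requires no passage to a subgroup $G_k$, and the proof of Lemma 1.1.3 produces only cyclically layered groups. ∎

# Part 2. Bicombings

In this part we prove that good groups have bicombings. The difficulty is to decide at what height a combing line should cross each edge space, since the crossing points of geodesics are unstable. We obtain a stable choice by comparing two distance functions, one that favours ascent and one that favours descent.

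We write $a\lesssim b$ for $a\le Kb$. Here, and in the notation $O(\cdot)$, the constants depend only on the groups, decompositions and elements that have been fixed.

## 2.1. Conical Bicombings

A bicombing is *conical* if
$$d(\sigma(x,y,s),\sigma(x',y',s))\lesssim(1-s)\,d(x,x')+s\,d(y,y')+1.\tag{C1}$$
Together with
$$d(\sigma(x,y,s),\sigma(x,y,s'))\lesssim|s-s'|\,d(x,y)+1,\tag{C2}$$
this implies the inequality that defines a bicombing. A conical bicombing is *straight* if, for each fixed vertical $g$ and each fixed $x$,
$$d(\sigma(x,g^nx,s),g^{\lfloor sn\rfloor}x)=O(1)\qquad(n\ge0,\ s\in[0,1]).$$
By (C1), it suffices to check this for one $x$ and one positive power of $g$. These notions transfer between a group and any connected graph on which it acts freely and cocompactly.

**Theorem 2.1.1.** *Every layered group has a straight conical bicombing.*

Fix a Seifert decomposition of $G$, or a cyclic decomposition whose vertex groups have straight conical bicombings. In the cyclic case, subdivide the tree, and call the old vertices pieces and the midpoints walls.

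Let $X$ be the associated tree of Cayley graphs, with metric $d$. It has a Cayley graph of the stabiliser over each vertex of the tree, and adjacent graphs are joined by edges along cosets of the edge groups. By a point of $X$ we mean a vertex. We identify a wall $W$ with the graph over it. For a piece $v$, let $X_v$ be the graph over $v$ together with the adjacent walls and the connecting edges. Extend $\chi$ equivariantly to $X$, and rescale it to be $\frac12$-Lipschitz.

An orbit of a free abelian subgroup of finite index identifies each wall with $\mathbb Z$ or $\mathbb Z^2$, up to bounded error. So $(1-s)p+sq$ is defined up to $O(1)$ for $p,q\in W$, and $\chi$ is affine up to $O(1)$. Each $X_v$ has a $G_v$-equivariant straight conical bicombing $\sigma_v$ such that
$$d\big(\sigma_v(p,q,s),(1-s)p+sq\big)=O(1)\quad\text{for $p,q$ in a wall of }X_v.\tag{A}$$

In the cyclic case, (A) follows from straightness. In the Seifert case, let $Q_v$ be a Cayley graph of $G_v/\langle z_v\rangle$. There is an equivariant quasi-isometry $(\mathrm{pr},\chi):X_v\to Q_v\times\mathbb R$, and we use constant-speed geodesics in both factors. Property (C1) follows by approximating triangles in $Q_v$ by trees. Straightness and (A) hold because the powers of an element $c$ of infinite order in a hyperbolic group form a quasigeodesic, with $|c^n|$ linear in $n\geq0$ up to $O(1)$.

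In the Seifert case the walls of $X_v$ project to quasi-lines in $Q_v$. These form finitely many orbits and their stabilisers have pairwise finite intersections. So their nearest-point projections to one another are uniformly bounded.

## 2.2. Gates

Define
$$d^\pm(x,p)=d(x,p)\pm(\chi(p)-\chi(x)).$$
These functions are $G$-invariant and lie between $d/2$ and $3d/2$. They satisfy the triangle inequality and are additive along geodesics. For a wall $W$ put
$$\alpha^\pm_W(x)=\min_{p\in W}d^\pm(x,p),\qquad \alpha_W=\alpha_W^++\alpha_W^-,\qquad h_W=\chi+\tfrac12(\alpha_W^+-\alpha_W^-).$$
These are uniformly Lipschitz functions of $x$. We have $d(x,W)\le\alpha_W(x)\le2d(x,W)$, and $h_W=\chi$ on $W$. If $p^\pm$ attain the minima, the inequalities $\alpha_W^\pm(x)\le d^\pm(x,p^\mp)$ give
$$\chi(p^+)\le h_W(x)\le\chi(p^-).\tag{B}$$

Let $W'$ be the wall that precedes $W$ on the path in the tree from $x$ to $W$. Put $\theta_W(x)=\alpha_W(x)+\alpha_{W'}(x)$, omitting the second term if there is no such wall.

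Next we define a line $\Lambda_W(x)\subset W$. In the cyclic case it is $W$. In the Seifert case, let $X_v\supset W$ be the piece on the side of $x$ (any adjacent piece if $x\in W$). Let $x'=x$ if $x\in X_v$, and otherwise let $x'$ be any point of $W'$. Then $\Lambda_W(x)$ is the $\langle z_v\rangle$-orbit of a point of $W$ whose image in $Q_v$ is nearest to $\mathrm{pr}(x')$.

For such a line $\Lambda$, let $\Lambda(h)$ be a point on it whose height is nearest to $h$. The *gate* of $x$ in $W$ is
$$\pi_W(x)=\Lambda_W(x)(h_W(x)).$$

**Lemma 2.2.1 (Gate Lemma).**

1. *The maps $\pi_W$ and $\theta_W$ are uniformly coarsely Lipschitz. Both $d(x,\pi_W(x))$ and $\theta_W(x)$ are $\lesssim d(x,W)+1$. The pieces $X_v$ are undistorted in $X$.*
2. *Suppose that $x$ lies over a piece, and let $W_1,W_2,\dots$ be the successive walls on a geodesic in the tree issuing from that piece. Put $x_i=\pi_{W_i}(x)$ and $\theta_i=\theta_{W_i}(x)$, with $x_0=x$ and $\theta_0=0$. Then $\theta_i-\theta_{i-1}\ge1$ and $d(x_{i-1},x_i)\lesssim\theta_i-\theta_{i-1}$.*

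*Proof.* (1) Move $x$ along an edge. The wall $W'$ can appear or disappear only when $\alpha_{W'}(x)=O(1)$, so $\theta_W$ changes by $O(1)$. In the Seifert case, the nearest point of $\mathrm{pr}(W)$ moves by $O(1)$, by hyperbolicity and the bound on projections. So in both cases the gate moves by $O(1)$. Points of $W$ are within $O(1)$ of their gates, whichever adjacent piece is used. This gives the stated estimates. Applying $\pi_W$ to everything beyond $W$, for each wall $W$ of $X_v$, defines a coarsely Lipschitz retraction onto $X_v$.

(2) Write $\alpha_i^\pm,\alpha_i,h_i,\Lambda_i$ for the objects associated to $x$ and $W_i$, with $\alpha_0=\alpha_{-1}=0$. Every path from $x$ to $W_i$ crosses $W_{i-1}$, so $\alpha_i^\pm\ge\alpha_{i-1}^\pm+\frac12$. Thus
$$D:=\theta_i-\theta_{i-1}=\alpha_i-\alpha_{i-2}\ge1.$$
If $i\le2$, then $x_{i-1}$ and $x_i$ are within $O(D)$ of $x$, by (1).

Let $i\ge3$. Since $\alpha^+$ and $\alpha^-$ both increase, $|h_i-h_{i-1}|\le D$. Let $p^\pm\in W_i$ attain $\alpha_i^\pm$. After it meets $W_{i-2}$, a geodesic from $x$ to $p^\pm$ has length at most $2D$, and it crosses $W_{i-1}$ at a point $r^\pm$.

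We claim that $r^\pm$ is within $O(D)$ of $\Lambda_{i-1}$ and that $p^\pm$ is within $O(D)$ of $\Lambda_i$. This is trivial in the cyclic case. In the Seifert case, projection to $\mathrm{pr}(W_j)$ is coarsely Lipschitz and sends $\mathrm{pr}(W_{j-1})$ close to $\mathrm{pr}(\Lambda_j)$. So a point of $W_j$ that is within $2D$ of $W_{j-1}$ is within $O(D)$ of $\Lambda_j$, which proves the claim.

Hence $d(\Lambda_{i-1}(h),\Lambda_i(h))\lesssim D$ for $h=\chi(p^\pm)$. Both lines lie in walls of one piece, so (A) and (C1) give the same estimate at all intermediate heights. By (B), these include $h_i$. Since $|h_i-h_{i-1}|\le D$, we get $d(x_{i-1},x_i)\lesssim D$. ∎

## 2.3. Constructing the Combing Lines

Let $x$ and $y$ lie over pieces, joined in the tree by the path $v_0,W_1,v_1,\dots,W_m,v_m$. Define $x_i$ and $\theta_i$ as in the Gate Lemma. Put $y_i=\pi_{W_i}(y)$ and $\eta_i=\theta_{W_i}(y)$, with $y_{m+1}=y$ and $\eta_{m+1}=0$. For fixed $s$ we define *marks* and give each a *label*:
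$$u_i=\sigma_{v_i}(x_i,y_{i+1},s),\qquad\lambda(u_i)=(1-s)\theta_i-s\eta_{i+1}\qquad(0\le i\le m),$$
$$w_i=(1-s)x_i+sy_i,\qquad\lambda(w_i)=(1-s)\theta_i-s\eta_i\qquad(1\le i\le m).$$
The labels are non-decreasing along the sequence $u_0,w_1,u_1,\dots,w_m,u_m$, and $\lambda(u_0)\le0\le\lambda(u_m)$.

Define $\Gamma:\mathbb R\to X$ by sending each label to its mark, interpolating between consecutive marks by the bicombing of their common piece, and extending constantly at both ends. Where labels coincide, use any of their marks. Set
$$\sigma(x,y,s)=\Gamma(0).$$

By (A), (C1) and the Gate Lemma,
$$d(u_{i-1},w_i)\lesssim(1-s)(\theta_i-\theta_{i-1})+1=\lambda(w_i)-\lambda(u_{i-1})+1,$$
$$d(w_i,u_i)\lesssim s(\eta_i-\eta_{i+1})+1=\lambda(u_i)-\lambda(w_i)+1.$$
Any two consecutive gaps between labels have sum at least 1. Therefore
$$d(\Gamma(\xi),\Gamma(\xi'))\lesssim|\xi-\xi'|+1.\tag{L}$$

We shall use the following *comparison principle*. Suppose that $\Gamma$ and $\Gamma'$ have runs of marks in the same pieces, and that corresponding marks and labels differ by at most $\delta$. Then $d(\Gamma(\xi),\Gamma'(\xi))\lesssim\delta+1$ for $\xi$ in the interval spanned by these labels of $\Gamma$. To see this, write $\xi$ as a convex combination of two consecutive labels, and let $\xi'$ be the same combination for $\Gamma'$. Then (C1) in the piece bounds $d(\Gamma(\xi),\Gamma'(\xi'))$, and (L) applies since $|\xi-\xi'|\le\delta$.

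In particular, our choices affect $\sigma$ only by $O(1)$. We may therefore make $\sigma$ equivariant, with exactly the right endpoints.

*Proof of (C2).* All gates are within $O(d(x,y))$ of $x$, and all $\theta_i$ and $\eta_i$ are $\lesssim d(x,y)$. So changing $s$ to $s'$ moves every mark and label by $O(|s-s'|d(x,y)+1)$, and the comparison principle applies.

*Proof of (C1).* By symmetry it suffices to replace $y$ by $y'$. Put $\delta=s\,d(y,y')+1$, and let $v_k$ be the last piece common to the two paths in the tree. We claim that
$$d(y_i,y_i')+|\eta_i-\eta_i'|\lesssim d(y,y')+1\qquad(1\le i\le k+1).$$
For $i\le k$ this is the Lipschitz property of the gates. The wall $W_{k+1}$, if it exists, separates $y$ from $y'$. So in every case $\eta_{k+1}$ and $d(y,y_{k+1})$ are $\lesssim d(y,y')$. The same holds for $y'$, and the claim follows.

Thus the marks $u_0,w_1,\dots,u_k$ and their labels move by $O(\delta)$. Moreover $\lambda(u_k)\ge-s\eta_{k+1}\ge-O(\delta)$. Apply the comparison principle at $\xi=\min\{0,\lambda(u_k)\}$. Since $|\xi|\lesssim\delta$, inequality (L) gives $d(\Gamma(0),\Gamma'(0))\lesssim\delta$.

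## 2.4. Straightness

Let $g$ be vertical. If $g$ fixes a vertex of the tree, a power of $g$ fixes a piece $v$. For points over $v$ we have $\sigma=\sigma_v$, and we are done.

Suppose that $g$ has an axis, with walls $W_i$ ($i\in\mathbb Z$) and $gW_i=W_{i+p}$. The common stabiliser $J$ of $W_0$ and $W_p$ meets $\ker\chi$ in a finite group. The common stabiliser of $W_0$ and $W_{2p}$ is $J\cap gJg^{-1}$. If it contains an element $z$ of infinite order, then $z$ and $g^{-1}zg$ have the same non-zero height and lie in the two-ended group $J$. So a power of $z$ commutes with $g$.

Replace $g$ by $g^2$, put $V_j=g^jW_0$, and choose points $o_j=g^jo_0\in V_j$. We have found a subgroup $Z$, trivial or vertical infinite cyclic, that commutes with $g$ and has finite index in the common stabiliser of $V_0$ and $V_1$. By local finiteness, for each fixed $R$:

$(\dagger)$ *A point of $V_j$ that is within $R$ of $V_{j-1}$ or $V_{j+1}$ is within $O(1)$ of $Zo_j$.*

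Let $D^\pm(j)$ be the infimum of $d^\pm$ on $V_0\times V_j$. We claim that
$$d^\pm(o_0,V_j)\le D^\pm(j)+O(1),\qquad d^\pm(V_0,o_j)\le D^\pm(j)+O(1).$$
Take a geodesic that realises $D^\pm(j)$ to within 1, and let it cross $V_0,\dots,V_j$ at $r_0,\dots,r_j$. Let $k$ be the first index with $d(r_k,r_{k+1})\le3d(o_0,o_1)$, or $k=j$ if there is none. For $i<k$ we have $d^\pm(r_i,r_{i+1})\ge d^\pm(o_i,o_{i+1})$. If $k=j$, this proves the first inequality. If $k<j$, use $(\dagger)$ to translate the geodesic by $Z$ so that $r_k$ is within $O(1)$ of $o_k$, and replace its initial part by $o_0,\dots,o_k$. The second inequality is symmetric.

It follows that
$$D^\pm(i)+D^\pm(j)\le D^\pm(i+j)\le D^\pm(i)+D^\pm(j)+O(1).$$
Hence $D^\pm(j)=\kappa^\pm j+O(1)$ for some constants $\kappa^\pm$. Fix $x$ over a piece on the axis, and let $y=g^nx$. For $0\le j\le n$,
$$\alpha^\pm_{V_j}(x)=\kappa^\pm j+O(1),\qquad\alpha^\pm_{V_j}(y)=\kappa^\mp(n-j)+O(1).$$
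The values at intermediate walls are sandwiched between these. So, with $\kappa=2(\kappa^++\kappa^-)$ and $\mu=\frac12(\kappa^+-\kappa^-)$, the following hold up to $O(1)$:
$$\theta_{V_j}(x)=\kappa j,\quad\theta_{V_j}(y)=\kappa(n-j),\quad h_{V_j}(x)=\chi(x)+\mu j,\quad h_{V_j}(y)=\chi(y)-\mu(n-j).$$

We may assume that $n$ is large. Choose $j=sn+O(1)$ with $V_j$ between $x$ and $y$, and let $w$ be the mark on $V_j$. Its label is $\kappa(j-sn)+O(1)=O(1)$, so $w$ is within $O(1)$ of $\sigma(x,y,s)$. Its height is
$$(1-s)\chi(x)+s\chi(y)+\mu(j-sn)+O(1)=\chi(o_j)+O(1).$$
By the Gate Lemma, the gates of $x$ in $V_j$ and $V_{j+1}$ are a bounded distance apart, as are the gates of $y$ in $V_j$ and $V_{j-1}$. By $(\dagger)$, both gates in $V_j$ lie within $O(1)$ of $Zo_j$. Hence so does their convex combination $w$. Comparing heights gives $d(w,o_j)=O(1)$. This proves straightness, and Theorem 2.1.1 follows by induction. ∎

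## 2.5. Relatively Hyperbolic Groups

**Proposition 2.5.1.** *If $G$ is hyperbolic relative to subgroups with bicombings, then $G$ has a bicombing.*

*Proof.* Let $d$ be a word metric on $G$. A *relative geodesic* is a geodesic in the Cayley graph obtained by adding all peripheral elements as generators. Peripheral subgroups are undistorted, and there is a constant $C$ with the following properties [O1, §3], [Hr, §8].

* Each vertex of a relative geodesic is within $C$ of every $d$-geodesic with the same endpoints.
* Suppose that corresponding endpoints of two relative geodesics are at most 1 apart. Then each vertex of one is within $C$ of a vertex of the other. Each edge of one whose endpoints are more than $C$ apart is matched by an edge of the other in the same peripheral coset, with corresponding endpoints within $C$.

Given $x$ and $y$, take a relative geodesic $p_0,\dots,p_k$ from $x$ to $y$, and put $t_i=d(x,p_i)$. The first property gives
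$$|t_j-t_i-d(p_i,p_j)|\le2C\qquad(i\le j).$$
To the $i$-th edge and $r\in[0,1]$ associate the *time* $(1-r)t_i+rt_{i+1}$ and a point. The point is $\sigma_P(p_i,p_{i+1},r)$ if the edge lies in a coset of the peripheral subgroup $P$, with bicombing $\sigma_P$, and is $p_i$ otherwise.

Consider points on the edges $i<j$, with parameters $r$ and $r'$. Their times differ by at least
$$(1-r)\,d(p_i,p_{i+1})+d(p_{i+1},p_j)+r'd(p_j,p_{j+1})-6C.$$
So the distance between them is $\lesssim1+|\text{difference of times}|$. The same holds for points on one edge.

Define $\sigma(x,y,s)$ to be a point with time $s\,d(x,y)$, choosing equivariantly and with the right endpoints. Then (C2) holds. If $x$ and $y$ move by at most 1, the second property and the peripheral bicombings show that each point is within $O(1)$ of a point for the new pair whose time differs by $O(1)$. So $\sigma(x,y,s)$ moves by $O(1)$. ∎

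# Part 3. Discs and Annuli

We now assemble the proofs of the theorems in the introduction.

## 3.1. The Proof of the Main Theorem

Suppose that $\phi$ is balanced. The Structure Theorem, Theorem 2.1.1 and Proposition 2.5.1 provide a bicombing of some $G_k$, and of $G$ itself when $H$ is free. This proves Theorem B and the first assertion of Theorem C.

Given an edge-loop $g_0,\dots,g_n=g_0$ in $G_k$, the points $\sigma(g_0,g_i,j/n)$ divide it into $O(n^2)$ loops of bounded length. So $G_k$, and hence $G$, satisfies a quadratic isoperimetric inequality. With Lemma 1.1.4, this proves Corollary A. If $G$ contains $\mathbb Z^2$, it is not hyperbolic, and its Dehn function is exactly quadratic by Gromov's gap theorem [Gr].

Next, a layered group with no $\mathbb Z^2$ is two-ended. Indeed, a Seifert decomposition of it must be a single piece with $G_v/\langle z_v\rangle$ finite. In a cyclic decomposition the vertex groups are two-ended by induction, so they are all commensurable. Any element with an axis would then commute with a power of a vertical elliptic element, giving $\mathbb Z^2$. So the group fixes a vertex. Consequently, in case (3) some $G_k$ is hyperbolic relative to two-ended subgroups, and $G$ is hyperbolic.

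For any $\phi$ there is an exponential upper bound. In a null-homotopic word of length $n$, move each $t$ to the left and each $t^{-1}$ to the right. At exponential cost we obtain $t^jwt^{-j}$, where $w$ has at most exponential length and is trivial in the hyperbolic group $H$.

Finally, let $\phi$ be unbalanced. Passing to some $G_k$ and changing the stable letter, we may assume that $\phi(a)=a^m$, with $a$ of infinite order and $|m|\ge2$. If $a=\phi(b)$, then $b^m=a=\phi(b)$ by injectivity, and we may replace $a$ by $b$. This can happen only finitely often, so we may assume that $a\notin\phi(H)$. Consider the null-homotopic word
$$(t^{-n}at^n)\,a\,(t^{-n}a^{-1}t^n)\,a^{-1}.$$
Since $a^{m^n+1}\notin\phi(H)$, its two excursions into the Bass–Serre tree have no edge in common. So in every van Kampen diagram, a $t$-corridor joins the first and last letters of $t^{-n}at^n$. One side of this corridor represents $a^{m^n}$ in $H$. As $\langle a\rangle$ is undistorted in $H$, the corridor has $\gtrsim|m|^n$ cells. ∎

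## 3.2. Conjugator Length

Cyclically layered groups are torsion-free, so the edge groups of their cyclic decompositions are infinite cyclic and $\chi$ is injective on them. We keep the space $X$ of Section 2.1.

**Lemma 3.2.1 (Divergence Lemma).** *Let $G$ be cyclically layered, and fix $a,b\in G$ with $\chi(a)=\chi(b)\ne0$. There is an integer $j\ge1$ such that, for all $g\in G$ and $n\in\mathbb Z$, either $a^jg=gb^j$ or*
$$|n|\lesssim R:=|g|+|a^{-n}gb^n|+1.$$

*Proof.* The case $G=\mathbb Z$ is trivial, so take a cyclic decomposition whose vertex groups satisfy the lemma. We are free to replace $(a,b)$ by $(a^k,b^k)$. Put $b'=gbg^{-1}$.

For a fixed vertex $v$ of the tree, the geodesics $[v,a^nv]$ and $[gv,gb^nv]$ have corresponding endpoints $O(R)$ apart. If $a$ and $b$ have different translation lengths, this gives $|n|\lesssim R$. Suppose that the translation lengths are equal and positive, and that $|n|/R$ is large. Then the axes of $a$ and $b'$ have a long, coherently oriented overlap, so $a^{-1}b'$ fixes an edge. It has height zero, so $a=b'$.

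There remains the case where $a$ and $b$ fix pieces $v$ and $w$. Fix points $x$ and $y$ over these pieces. After passing to powers, each wall stabiliser contains a unique element of height $\chi(a)$. Let $W_1,\dots,W_m$ be the walls between $v$ and $gw$, and let $z_1,\dots,z_m$ be the corresponding elements.

Geodesics from $x$ to $gy$ and from $a^nx$ to $gb^ny$ have length $O(R)$. Let them cross $W_i$ at $r_i$ and $r_i'$. Comparing heights gives $d(r_i',z_i^nr_i)\lesssim R$. Put $(z_0,r_0)=(a,x)$ and $(z_{m+1},r_{m+1})=(b',gy)$. Then for $0\le i\le m$,
$$d(r_i,r_{i+1})+d(z_i^nr_i,z_{i+1}^nr_{i+1})\lesssim R.$$
These four points lie in a single piece, which is undistorted. Up to the action of $G$, there are finitely many possibilities for a piece together with one pair $(z_i,r_i)$ in it. So the inductive hypothesis applies with a uniform constant and a uniform $j$. If $|n|/R$ is large, then $z_i^j=z_{i+1}^j$ for every $i$, and hence $a^j=b'^j$. ∎

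**Proposition 3.2.2.** *In a cyclically layered group, conjugate elements $u,u'$ are conjugate by an element of length $\lesssim n:=|u|+|u'|$.*

*Proof.* We use the same induction. Fix a basepoint $o\in X$.

Suppose that $u$ has an axis in the tree, and let $u'=huh^{-1}$. A geodesic from $o$ to $uo$ crosses a $\langle u\rangle$-translate of each wall on the axis, and similarly for $u'$. So, after multiplying $h$ by a power of $u'$, there is a wall $W$ such that both $W$ and $hW$ are within $O(n)$ of $o$.

Write $W=cW_0$ and $hW=c'W_0$, where $|c|,|c'|\lesssim n$ and $W_0$ comes from a fixed finite set of walls. Then $h=c'z^kc^{-1}$, where $z$ generates the stabiliser of $W_0$. Both $g=c^{-1}uc$ and $z^kgz^{-k}=c'^{-1}u'c'$ have length $\lesssim n$. By the Divergence Lemma with $a=b=z$, either $|k|\lesssim n$, or $z^j$ commutes with $g$ and we may reduce $k$ modulo $j$. Either way we obtain a conjugator of length $\lesssim n$.

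Suppose now that $u$ is elliptic. A geodesic from $o$ to $uo$ passes over a vertex fixed by $u$. So, at cost $O(n)$, we may conjugate $u$ and $u'$ into vertex groups of the quotient graph of groups. There they have length $\lesssim n$, since pieces are undistorted.

By Bass–Serre theory there is a chain $u=u_0,u_1,\dots,u_r=u'$ in which consecutive terms are conjugate in a vertex group or by a stable letter, and the intermediate terms lie in the finitely many images of edge groups. All terms have height $\chi(u)$. So there are boundedly many possible intermediate terms, each of length $\lesssim n$. After deleting repetitions, $r$ is bounded, and by induction each step costs $O(n)$. ∎

*Proof of Theorem C.* The bicombing was constructed in Section 3.1. Antolín and Sale [AS] proved that the conjugator length function of a relatively hyperbolic group is bounded, up to the usual equivalence, by the maximum of those of its peripheral subgroups plus a linear function. So the linear bound follows from the Structure Theorem and Proposition 3.2.2. Given a conjugator $h$ of linear length, fill $huh^{-1}u'^{-1}$ by a diagram of quadratic area and identify the two arcs labelled $h$. ∎

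## References

[AS] Y. Antolín and A. Sale, *Permute and conjugate: the conjugacy problem in relatively hyperbolic groups*, Bull. London Math. Soc. 48 (2016).

[BF1] M. Bestvina and M. Feighn, *Bounding the complexity of simplicial group actions on trees*, Invent. Math. 103 (1991).

[BF2] M. Bestvina and M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992).

[BG] M. R. Bridson and D. Groves, *The quadratic isoperimetric inequality for mapping tori of free group automorphisms*, Mem. Amer. Math. Soc. 203 (2010).

[BH] M. Bestvina and M. Handel, *Train tracks and automorphisms of free groups*, Ann. of Math. 135 (1992).

[Bo1] B. Bowditch, *Cut points and canonical splittings of hyperbolic groups*, Acta Math. 180 (1998).

[Bo2] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

[Br] P. Brinkmann, *Hyperbolic automorphisms of free groups*, Geom. Funct. Anal. 10 (2000).

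[BRS] M. R. Bridson, T. Riley and A. Sale, *Conjugator length in finitely presented groups*, arXiv:2607.20401.

[BW] H. Bigdely and D. Wise, *Quasiconvexity and relatively hyperbolic groups that split*, Michigan Math. J. 62 (2013).

[DK] F. Dahmani and Suraj Krishna M S, *Relative hyperbolicity of hyperbolic-by-cyclic groups*, Groups Geom. Dyn. 17 (2023).

[DL] F. Dahmani and R. Li, *Relative hyperbolicity for automorphisms of free products and free groups*, J. Topol. Anal. 14 (2022).

[DS] C. Druţu and M. Sapir, *Tree-graded spaces and asymptotic cones of groups*, Topology 44 (2005).

[Du] M. Dunwoody, *The accessibility of finitely presented groups*, Invent. Math. 81 (1985).

[GaL] F. Gautero and M. Lustig, *The mapping-torus of a free group automorphism is hyperbolic relative to the canonical subgroups of polynomial growth*, arXiv:0707.0822.

[Gh] P. Ghosh, *Relative hyperbolicity of free-by-cyclic extensions*, Compos. Math. 159 (2023).

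[Gi] C. Gillis, *Conjugator length in iterated cyclic amalgams of free groups*, arXiv:2609.21116.

[Gr] M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, Springer, 1987.

[GuL] V. Guirardel and G. Levitt, *Trees of cylinders and canonical splittings*, Geom. Topol. 15 (2011).

[Hr] G. C. Hruska, *Relative hyperbolicity and relative quasiconvexity for countable groups*, Algebr. Geom. Topol. 10 (2010).

[Kr] Swathi Krishna, *Relative hyperbolicity of ascending HNN extension of groups*, arXiv:2412.08140.

[Le] G. Levitt, *Automorphisms of hyperbolic groups and graphs of groups*, Geom. Dedicata 114 (2005).

[Ma] N. Macura, *Quadratic isoperimetric inequality for mapping tori of polynomially growing automorphisms of free groups*, Geom. Funct. Anal. 10 (2000).

[Mo] C. Moioli, *Graphes de groupes et groupes co-hopfiens*, thesis, Toulouse, 2013.

[Mu] J. P. Mutanguha, *The dynamics and geometry of free group endomorphisms*, Adv. Math. 384 (2021).

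[O1] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).

[O2] D. Osin, *Elementary subgroups of relatively hyperbolic groups and bounded generation*, Internat. J. Algebra Comput. 16 (2006).

[Se] Z. Sela, *Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II*, Geom. Funct. Anal. 7 (1997).

[Su] Q. Sun, *Quadratic isoperimetric inequality for mapping tori of hyperbolic groups*, arXiv:2312.08954.
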